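\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\Cst}{\mathrm{C}^*}
\newcommand{\Cr}{\mathrm{C}^*_{\mathrm r}}
\newcommand{\dn}{\dim_{\mathrm{nuc}}}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Vv}{\mathcal V}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\TT}{\mathbf T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dad}{DAD}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\title[Continuous matchings and nuclear dimension]{Continuous matchings and the nuclear dimension of twisted groupoid $\Cst$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

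\begin{document}

\begin{abstract}
Let $E$ be a twist over a second-countable, principal, \'etale groupoid $G$ whose unit space has covering dimension $N$. We prove that if $G$ has finite dynamic asymptotic dimension $d$, then the reduced twisted groupoid $\Cst$-algebra has nuclear dimension at most $N+1$, whatever the value of $d$. The previous bound was $(N+1)(d+1)-1$. The new bound is attained when $N=0$, and it exceeds the true value by at most one when the orbits are discrete. It passes to increasing unions, and so it also covers many groupoids of infinite dynamic asymptotic dimension. The main tool is a continuous version, over a finite-dimensional unit space, of a matching theorem of Guo, Li, Zhang and Zhu. As an application, the crossed product of a compact metrizable space $X$ by a free action of any countable abelian group has nuclear dimension at most $\dim X+1$.
\end{abstract}

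\maketitle

\section{Introduction}

Nuclear dimension, introduced by Winter and Zacharias \cite{WZ}, extends covering dimension from spaces to $\Cst$-algebras. For a simple, separable, unital $\Cst$-algebra its only finite values are $0$ and $1$ \cite{CETWW}, so in that setting one finite upper bound is as good as another. Without simplicity every value occurs and the size of a bound matters. Good bounds have been hard to obtain: the nuclear dimension of the Toeplitz algebra was determined only in \cite{BW}, and a uniform bound for graph algebras is very recent \cite{EFS}.

For groupoid $\Cst$-algebras the standard source of upper bounds is the dynamic asymptotic dimension of Guentner, Willett and Yu. Let $G$ be a second-countable, principal, \'etale groupoid with dynamic asymptotic dimension $d$ and with unit space of dimension $N$. They proved in \cite[Theorem~8.6]{GWY} that $\Cr(G)$ has nuclear dimension at most
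\begin{equation}\label{old}
(N+1)(d+1)-1.
\end{equation}
Courtney, Duwenig, Georgescu, an Huef and Viola extended this to the algebra $\Cr(E;G)$ of a twist $E$ over $G$ \cite[Theorem~4.1]{CDGHV}. B\"onicke and Li then obtained the same bound without principality \cite{BL}, and an Huef and Williams proved multiplicative bounds in the presence of large isotropy groups \cite{HW}. The product in \eqref{old} arises because the algebra is cut into $d+1$ subhomogeneous pieces, each of which needs $N+1$ colors.

Two results from this year suggest that $d$ should not appear at all. By a preprint of OpenAI \cite{OAI}, a separable $\Cst$-algebra with finite nuclear dimension and no nonzero elementary subquotient has nuclear dimension at most $1$. This does not apply to $\Cr(E;G)$ if even one orbit of $G$ is discrete. Guo, Li, Zhang and Zhu \cite{GLZZ} proved that the uniform Roe algebra of a bounded geometry space with Property~A has nuclear dimension at most $1$. There discrete orbits are present, but the unit space is a Stone--\v Cech compactification, so that arbitrary choices on the underlying discrete set are automatically continuous.

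Our main result (Theorem~\ref{main}) is that, under the hypotheses of \cite[Theorem~4.1]{CDGHV},
\[
\dn\big(\Cr(E;G)\big)\le N+1 .
\]
This is strictly smaller than \eqref{old} whenever $d\ge1$ and $(N,d)\neq(0,1)$. To our knowledge it is new even for the trivial twist, and even for free actions of $\ZZ$ when $N\ge1$, where the known bound was $2N+1$ \cite[Corollary~2.5]{ALSS}. Since $d$ has disappeared, the bound also holds when $G$ is only an increasing union of open subgroupoids of finite dynamic asymptotic dimension. For such groupoids \eqref{old} may give no information.

The overall scheme of the proof is the one used for uniform Roe algebras in \cite{GLZZ}. We cut the orbits into bounded pieces by a system of walls. The part of the algebra away from the walls is subhomogeneous and costs $N+1$ colors. Each point near a wall is matched with many well-separated partners having almost the same surroundings, and an approximately central unitary then moves the walls onto the partners, at the cost of one more color. The matching in \cite[Proposition~2.1]{GLZZ} comes from Hall's theorem and a diagonal argument, and these give no continuity. Our main new ingredient, Theorem~\ref{matching}, is a matching implemented by finitely many open bisections over a unit space that may be connected. Its proof uses two familiar devices: choosing a thin layer by the pigeonhole principle, as in ball-carving arguments (see \cite{AB}), and induction on the dimension of boundaries, as in marker lemmas (see \cite{Sz}). To combine them we allow the walls to have gaps, and we keep the gaps too sparse to be crossed.

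We complement the theorem with a lower bound, which shows that the nuclear dimension is $N$ or $N+1$ when the points with discrete orbit form a set of dimension $N$ (Proposition~\ref{lower}). When $N=0$ we obtain the exact value (Corollary~\ref{ample}). We do not know whether $N+1$ can be replaced by $\max\{N,1\}$. Our method uses principality, so apart from the groupoids in Corollary~\ref{nonprincipal} we do not improve on \cite{BL} in the presence of isotropy.

\subsubsection*{Structure of the paper}
Section~\ref{sec:prelim} collects the results that we quote and sets up a metric on the orbits. Section~\ref{sec:matching} contains the matching theorem. In Section~\ref{sec:main} we prove the main theorem, and in Section~\ref{sec:applications} we give the lower bound and the applications.

\section{Preliminaries}\label{sec:prelim}

\subsection{Groupoids and twists}
All groupoids are second-countable, locally compact and Hausdorff, and our conventions are those of \cite[Section~2]{CDGHV}. Let $G$ be a principal, \'etale groupoid with unit space $X$, range map $r$ and source map $s$. We write $(x,y)$ for the unique arrow with range $x$ and source $y$, when there is one, and $[x]$ for the orbit of $x$.

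Let $(E,\iota,\pi)$ be a twist over $G$, that is, a central extension $X\times\TT\to E\to G$. The map $\pi\colon E\to G$ has continuous local sections. The algebra $A=\Cr(E;G)$ is the reduced completion of the convolution algebra $C_c(E;G)$ of $\TT$-equivariant functions in $C_c(E)$. It contains $C_0(X)$, and restriction to $X$ extends to a conditional expectation $\Delta\colon A\to C_0(X)$. For $a\in C_c(E;G)$ the modulus of $a$ descends to $G$, and we write $|a(x,y)|$ for its value at $(x,y)$. We say that $a$ is \emph{supported over} $S\subset G$ if $\pi(\supp a)\subset S$.

The elements supported over open bisections span $C_c(E;G)$. If $a$ is such an element, then $\|a\|=\|a\|_\infty$. Multiplying $a$ on the left or right by $f\in C_0(X)$ multiplies it pointwise by $f\circ r$ or $f\circ s$, respectively.

\subsection{Covering, nuclear and dynamic asymptotic dimension}
We abbreviate ``completely positive and contractive'' to c.p.c. By \cite[Lemma~2.10]{CDGHV}, $\dn(A)\le m$ if and only if for every finite $\Ff\subset A$ and $\eps>0$ there are finite-dimensional $\Cst$-algebras $F_0,\dots,F_m$, c.p.c.\ maps $\psi_i\colon A\to F_i$ and c.p.c.\ order zero maps $\phi_i\colon F_i\to A$ such that $\|a-\sum_i\phi_i\psi_i(a)\|<\eps$ for $a\in\Ff$. It is enough to take $\Ff$ inside a set with dense linear span. Nuclear dimension does not increase on passing to quotients, hereditary subalgebras or inductive limits, and $\dn(C_0(Y))=\dim Y$ for second-countable $Y$ \cite[Propositions~2.3--2.5]{WZ}.

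We have $\dad(G)\le d$ if for every open precompact $V\subset G$ there are open sets $U_0,\dots,U_d\subset X$ covering $r(V)\cup s(V)$ such that each $V\cap G|_{U_i}$ generates a precompact subgroupoid \cite[Definition~5.1]{GWY}. We will use the following known results.

\begin{prop}\label{quoted}
Let $(E,\iota,\pi)$ be a twist over a principal, \'etale groupoid $G$.
\begin{enumerate}
\item \cite[Theorem~3.1]{CDGHV} If $X$ is not compact, then the minimal unitization of $\Cr(E;G)$ is the reduced algebra of a twist over the Alexandrov groupoid $\widetilde G=G\cup\{\infty\}$. This groupoid is principal and \'etale with compact unit space, $\dad(\widetilde G)=\dad(G)$, and $\dim\widetilde G^{(0)}=\dim X$.
\item \cite[Lemma~2.5]{CDGHV} If $H\subset G$ is an open subgroupoid, then extension by zero embeds $\Cr(\pi^{-1}(H);H)$ in $\Cr(E;G)$.
\item \cite[Proposition~4.3]{CDGHV} If $H$ is also precompact, and so is covered by finitely many open bisections, then $\dn(\Cr(\pi^{-1}(H);H))\le\dim H^{(0)}\le\dim X$.
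\item \cite[Corollary~8.25]{GWY} If $\dad(G)<\infty$, then $G$ is amenable.
\end{enumerate}
\end{prop}

From dimension theory we need the countable closed sum theorem \cite[Theorem~1.5.3]{Eng} and the following standard fact.

\begin{lemma}\label{dimstep}
Let $Y$ be a compact metrizable space with $\dim Y\le N$, let $\mathcal U$ be an open cover of $Y$, and let $F\subset Y$ be closed with $\dim F\le m$, where $m\ge0$. There is a finite family $\Vv$ of pairwise disjoint open sets, each contained in a member of $\mathcal U$, such that no point lies in the closures of more than $N+1$ members of $\Vv$, and $\dim(F\setminus\bigcup\Vv)\le m-1$.
\end{lemma}

\begin{proof}
Take a finite open refinement $\{U_i\}$ of $\mathcal U$ of order at most $N+1$, and closed sets $K_i\subset U_i$ that still cover $Y$. By the separation theorem \cite[Theorem~1.5.13]{Eng} there are open sets $U_i'$ with $K_i\subset U_i'\subset\overline{U_i'}\subset U_i$ and $\dim(F\cap\partial U_i')\le m-1$. Put $V_i=U_i'\setminus\bigcup_{j<i}\overline{U_j'}$. A point outside $\bigcup_i V_i$ lies in some $\partial U_i'$, so the sum theorem finishes the proof.
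\end{proof}

\subsection{A metric on the orbits}
In this subsection $G$ is principal and \'etale, and $X$ is compact. A \emph{length function} is a continuous map $\ell\colon G\to[0,\infty)$ such that $\ell^{-1}(0)=X$, $\ell(\gamma^{-1})=\ell(\gamma)$, $\ell(\gamma\gamma')\le\ell(\gamma)+\ell(\gamma')$, and $\{\ell\le\lambda\}$ is compact for all $\lambda$. These are well known to exist (compare \cite{MW}).

\begin{lemma}\label{length}
For every compact $K\subset G$ there is a length function with $\ell<1$ on $K$.
\end{lemma}

\begin{proof}
Since $G$ is $\sigma$-compact and $X$ is compact and open, there is a continuous, proper, symmetric function $\omega\colon G\to[0,\infty)$ that vanishes on $X$ and is at least $1$ elsewhere. Let $\ell(\gamma)$ be the infimum of $\sum_i\omega(\gamma_i)$ over all factorizations $\gamma=\gamma_1\cdots\gamma_m$. Products of open sets are open, so $\{\ell<\lambda\}$ is open. A factorization with sum at most $\lambda$ has at most $\lambda$ non-unit factors, all in the compact set $\{\omega\le\lambda\}$. Hence the infimum is attained and $\{\ell\le\lambda\}$ is compact. So $\ell$ is a length function, and it remains to rescale it.
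\end{proof}

Fix a length function. Put $\rho(x,y)=\ell((x,y))$ if $x$ and $y$ lie in the same orbit, and $\rho(x,y)=\infty$ otherwise. \emph{Metric words always refer to $\rho$, and topological words to the given topology of $X$.} We write
\[
B(x,\lambda)=\{y:\rho(x,y)\le\lambda\},\qquad B(Y,\lambda)=\bigcup_{x\in Y}B(x,\lambda).
\]
Sets $Y$ and $Y'$ are \emph{more than $\lambda$ apart} if $\rho(y,y')>\lambda$ for all $y\in Y$ and $y'\in Y'$. A set is \emph{$\lambda$-separated} if any two of its points are more than $\lambda$ apart. A \emph{$\lambda$-chain} is a finite sequence whose consecutive terms are at distance at most $\lambda$. The \emph{$\lambda$-components} of $Y$ are the classes of points joined by $\lambda$-chains in $Y$, and $Y$ is \emph{$\lambda$-bounded} if its $\lambda$-components have uniformly bounded diameter.

\begin{lemma}\label{metric}
Let $\lambda,\delta>0$ and $Y\subset X$.
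\begin{enumerate}
\item The number $b(\lambda)=\sup_x|B(x,\lambda)|$ is finite. If $Y$ is compact, then so is $B(Y,\lambda)$. If $Y$ is open, then so is $\{x:\rho(x,Y)<\lambda\}$.
\item Points more than $\lambda$ apart have neighborhoods more than $\lambda$ apart, and every point has a $\lambda$-separated neighborhood.
\item Let $Y$ be compact. If $Y$ is $\lambda$-bounded, then so is some open neighborhood of $Y$. If $Y$ meets each ball of radius $\lambda$ in at most $p$ points, then so does some open neighborhood of $Y$.
\item If $g\in C(X)$ is nonnegative, then there is a $\delta$-Lipschitz $f\in C(X)$ with $g\le f\le\|g\|$ and $\supp f\subset B(\supp g,\|g\|/\delta)$.
\item If $\dad(G)\le d$, then $X$ is covered by $d+1$ open $\lambda$-bounded sets.
\item If $Y$ is compact and $\lambda$-bounded, then the space of its $\lambda$-components, with the quotient topology, is compact and metrizable of dimension at most $\dim X$.
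\end{enumerate}
\end{lemma}

\begin{proof}
For (1), note that $\{\ell\le\lambda\}$ is covered by finitely many bisections, and that $r$ is continuous and open. Since $X$ is open in $G$, the subsets $\{\rho\le\lambda\}$ and $\{0<\rho\le\lambda\}$ of $X\times X$ are images of compact subsets of $G$, and so are compact. This gives (2).

It also shows that the $\lambda$-chains consisting of $p+1$ distinct points form a compact subset of $X^{p+1}$, and so do the $(p+1)$-tuples of distinct points lying in a common ball of radius $\lambda$. By (1), a set is $\lambda$-bounded exactly when, for some $p$, it contains no chain of the first kind. A compact subset of $X^{p+1}$ that misses $Y^{p+1}$ also misses $U^{p+1}$ for some open $U\supset Y$. This gives (3).

For (4), let $f(x)$ be the maximum over $r^{-1}(x)$ of the function $\max\{0,g\circ s-\delta\ell\}\in C_c(G)$. Then $f$ is lower semicontinuous because $r$ is open, and upper semicontinuous because this function has compact support. The other properties are clear. For (5), apply the definition of $\dad$ to $\{\ell<\lambda+1\}$.

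For (6), let $D$ bound the diameters of the components. Two points of a component are joined by a $\lambda$-chain in $Y$ with $b(D)$ terms, so the equivalence relation is closed. Hence the quotient is compact and metrizable. By (2), $Y$ is a finite union of compact $D$-separated sets. The quotient map embeds each of them, and the sum theorem applies.
\end{proof}

\section{Continuous matchings}\label{sec:matching}

This section is devoted to the following theorem. In it, $J$ is the system of walls, and the cover $O_1,\dots,O_P$ records which points have similar surroundings.

\begin{thm}\label{matching}
Let $(E,\iota,\pi)$ be a twist over a principal, \'etale groupoid $G$ with compact unit space $X$, and fix a length function. Suppose that $N=\dim X$ and $d=\dad(G)$ are finite. Let $O_1,\dots,O_P$ be an open cover of $X$, and let $n\geq 1$ and $R\ge1$. Then there are a continuous $g\colon X\to[0,1]$, a finite set $I$, a map $\tau\colon I\to\{1,\dots,P\}$ and open bisections $S_{\alpha,k}$ for $\alpha\in I$ and $1\le k\le n$ such that, with $J=\supp g$ and $T_{\alpha,k}=r(S_{\alpha,k})$:
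\begin{enumerate}
\item the set $W_\alpha=s(S_{\alpha,k})$ does not depend on $k$, both $W_\alpha$ and $T_{\alpha,k}$ lie in $O_{\tau(\alpha)}$, and $\pi$ has a continuous section over $S_{\alpha,k}$;
\item $B(J,R)\subset\bigcup_\alpha W_\alpha$;
\item any two of the sets $J$ and $T_{\alpha,k}$ are more than $R$ apart;
\item the open set $\{g<1\}$ is $1$-bounded.
\end{enumerate}
\end{thm}

We call the sets $T_{\alpha,k}$ \emph{targets}. We begin with the finite problem that has to be solved at each point.

\begin{lemma}\label{counting}
Let $\Omega\subset X$ be finite, let $\tau\colon\Omega\to\{1,\dots,P\}$, and let $\Lambda>0$. Let $\Omega_1,\dots,\Omega_M$ be disjoint subsets of $\Omega$, where $M=nP^2b(\Lambda)$. Then there are an index $m$ and points $y_k(x)\in\Omega$, for $x\in\Omega_m$ and $1\le k\le n$, such that $\tau(y_k(x))=\tau(x)$ and
\[
\rho\big(y_k(x),y_{k'}(x')\big)>\Lambda\quad\text{whenever }(x,k)\ne(x',k').
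\]
\end{lemma}

\begin{proof}
Put $u_i=|\tau^{-1}(i)|$, and relabel so that $u_1\le\dots\le u_P$. For each $i$, fewer than $M/P$ of the sets $\Omega_m$ contain more than $Pu_i/M$ points of $\tau^{-1}(i)$. So there is an $m$ with $|\Omega_m\cap\tau^{-1}(i)|\le Pu_i/M$ for all $i$.

Choose the points $y_k(x)$ one at a time, in increasing order of $\tau(x)$. When we reach a pair $(x,k)$ with $\tau(x)=i$, the number of points already chosen is less than $n\sum_{j\le i}Pu_j/M\le u_i/b(\Lambda)$. The balls of radius $\Lambda$ around them contain fewer than $u_i$ points in total, so some point of $\tau^{-1}(i)$ is still available.
\end{proof}

We construct the matching in $(d+1)(N+1)$ stages. A point close to a target from an earlier stage cannot be used as a partner, and we will not try to match such a point either. This leaves gaps in the walls, and the last step of the proof shows that they are harmless.

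\begin{proof}[Proof of Theorem~\ref{matching}]
Put
\begin{gather*}
p=(d+1)(N+1)^2,\qquad L=4R+3,\qquad w=pL+2R+2,\\
\Lambda=2w,\qquad M=nP^2b(\Lambda),\qquad \Theta=3w(M+1).
\end{gather*}
We call the numbers $3w,6w,\dots,3Mw$ \emph{heights}. The closed intervals of radius $w$ around them are disjoint and lie in $[2,\Theta)$.

\medskip\noindent\emph{Step 1: blocks.}
Cover $X$ by open $(2\Theta+\Lambda+1)$-bounded sets $U_0,\dots,U_d$. Then each $B(U_i,\Theta)$ is $(\Lambda+1)$-bounded. Choose continuous functions $g_i\colon X\to[0,\Theta]$ supported in $U_i$ with $\max_i g_i=\Theta$ everywhere. Lemma~\ref{metric}(4) turns them into continuous $1$-Lipschitz functions $f_i\colon X\to[0,\Theta]$ such that $\max_if_i=\Theta$ and each $\{f_i>0\}$ is $(\Lambda+1)$-bounded. Let $D$ bound the diameters of the $(\Lambda+1)$-components of all these sets.

Put $C_i=\{f_i\ge2\}$ and $C_i'=\{f_i\ge1\}$. Let $q_i\colon C_i'\to Y_i$ be the quotient map onto the space of $(\Lambda+1)$-components of $C_i'$. By Lemma~\ref{metric}(6), $Y_i$ is compact and metrizable with $\dim Y_i\le N$. We call the $\Lambda$-components of $C_i$ the \emph{$i$-blocks}. Each $i$-block is finite and lies in a single fiber of $q_i$.

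\medskip\noindent\emph{Step 2: what each stage produces.}
The stages are indexed by the pairs $(i,\nu)$ with $0\le i\le d$ and $0\le\nu\le N$, in lexicographic order. Put $F_{i,-1}=Y_i$. Stage $(i,\nu)$ will produce finitely many new indices $\alpha$ with bisections $S_{\alpha,k}$ satisfying (1), an open set $\Sigma_{i,\nu}\subset X$, and a closed set $F_{i,\nu}\subset F_{i,\nu-1}$ with $\dim F_{i,\nu}\le N-\nu-1$. Let $\Sigma'$ be the union of the sets $\Sigma_{i',\nu'}$ from earlier stages, and define the open set
\[
Z=\{x:\rho(x,\Sigma')<R+1\}.
\]
We will arrange the following.
\begin{itemize}
\item[(A)] The new targets are more than $R$ apart from one another and from all earlier targets.
\item[(B)] The set $\Sigma_{i,\nu}$ contains the closures of the new targets, and it meets each ball of radius $w$ in at most $N+1$ points.
\item[(C)] If $\kappa$ is an $i$-block with $q_i(\kappa)\in F_{i,\nu-1}\setminus F_{i,\nu}$, then there is a height $h$ such that every $z\in\kappa$ with $|f_i(z)-h|\le w$ lies in $Z$ or in one of the new sets $W_\alpha$.
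\end{itemize}
In Steps 3 and 4 we carry out stage $(i,\nu)$, and we drop the subscript $i$ from $f_i$, $q_i$, $C_i$, $C_i'$ and $Y_i$. Let $T'$ be the closure of the union of the earlier targets. By (B) for the earlier stages, the compact set $B(T',R)$ is contained in $Z$.

\medskip\noindent\emph{Step 3: choices near one point of $Y$.}
Fix $c\in Y$. The finite set $c_0=q^{-1}(c)\cap C$ is a union of blocks. For $x\in c_0$ choose $\tau(x)$ with $x\in O_{\tau(x)}$. For each block $\kappa\subset c_0$, apply Lemma~\ref{counting} to $\Omega=\kappa\setminus Z$ and its $M$ disjoint subsets $\{x\in\Omega:|f(x)-h|\le w\}$, one for each height $h$. This selects a height $h(\kappa)$. Call $x\in\kappa\setminus Z$ \emph{active} if $|f(x)-h(\kappa)|\le w$. Each active $x$ has partners $y_1(x),\dots,y_n(x)$ in $(\kappa\setminus Z)\cap O_{\tau(x)}$. Distinct blocks are more than $\Lambda$ apart, so the partners of all the active points of $c_0$ are pairwise more than $\Lambda$ apart.

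By Lemma~\ref{metric}(2) we can choose pairwise disjoint compact neighborhoods
\[
Q'_{x,k}\subset\big(O_{\tau(x)}\cap\{f>1\}\big)\setminus B(T',R)
\]
of the points $y_k(x)$ whose union $Q'(c)$ is $\Lambda$-separated. Next, for each block $\kappa\subset c_0$ and each $x\in\kappa$, choose an open neighborhood $Q_x\subset\{f>1\}$ of $x$ so small that:
\begin{itemize}
\item[(a)] $Q_x$ and $Q_{x'}$ are more than $\Lambda$ apart if $x$ and $x'$ lie in different blocks;
\item[(b)] if $|f(x)-h(\kappa)|>w$, then $|f-h(\kappa)|>w$ on $Q_x$, and if $x\in Z$, then $Q_x\subset Z$;
\item[(c)] if $x$ is active, then $Q_x\subset O_{\tau(x)}$, and for each $k$ there is an open bisection $S_{x,k}$ with source $Q_x$ and range inside $Q'_{x,k}$, over which $\pi$ has a continuous section and on which $q\circ r=q\circ s$.
\end{itemize}
To obtain (c), note that $x$ and $y_k(x)$ are joined by a $\Lambda$-chain in $C$. So the arrow $(y_k(x),x)$ lies in the open subgroupoid generated by the arrows of length less than $\Lambda+1$ between points of $\{f>1\}$. On this subgroupoid $q\circ r=q\circ s$, and we take for $S_{x,k}$ a small bisection inside it containing $(y_k(x),x)$. Finally, put
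\[
V_c=Y\setminus q\Big(C\setminus\bigcup_{x\in c_0}Q_x\Big).
\]
This is an open neighborhood of $c$.

\medskip\noindent\emph{Step 4: completing the stage.}
Apply Lemma~\ref{dimstep} to the cover $\{V_c\}_{c\in Y}$ and the closed set $F_{i,\nu-1}$, with $m=N-\nu$. Let $\Vv$ be the resulting family, and put $F_{i,\nu}=F_{i,\nu-1}\setminus\bigcup\Vv$. For $V\in\Vv$ choose $c(V)$ with $V\subset V_{c(V)}$, and use for $V$ the data of Step~3 at $c(V)$. The new indices are the pairs $\alpha=(V,x)$, where $x$ is active for $c(V)$. Put
\[
\tau(\alpha)=\tau(x),\qquad W_\alpha=Q_x\cap q^{-1}(V),\qquad S_{\alpha,k}=S_{x,k}\cap s^{-1}(W_\alpha).
\]
The set $W_\alpha$ is open in $X$ because $Q_x$ is open in $X$ and contained in $C'$. By (c), condition (1) holds and $T_{\alpha,k}\subset Q'_{x,k}\cap q^{-1}(V)$.

Two new targets belonging to the same $V$ are more than $\Lambda$ apart by the choice of the $Q'_{x,k}$. Points of targets belonging to different members of $\Vv$ lie in different fibers of $q$, so they too are more than $\Lambda$ apart. All new targets miss $B(T',R)$. This proves (A).

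The new targets lie in the compact set $\bigcup_{V}\big(Q'(c(V))\cap q^{-1}(\overline V)\big)$. The points of $C'$ in a ball of radius $w$ are within $\Lambda$ of each other, so they have the same image under $q$. That image lies in at most $N+1$ of the sets $\overline V$, and each $Q'(c(V))$ meets the ball at most once. So the compact set meets the ball in at most $N+1$ points. Lemma~\ref{metric}(3) now provides $\Sigma_{i,\nu}$ as in (B).

For (C), let $\kappa'$ be a block with $q(\kappa')\in V\in\Vv$. Then $\kappa'$ is covered by the sets $Q_x$ chosen at $c(V)$. By (a), it meets only sets $Q_x$ with $x$ in one block $\kappa$. Put $h=h(\kappa)$, and suppose that $z\in\kappa'\cap Q_x$ and $|f(z)-h|\le w$. By (b), $|f(x)-h|\le w$. Either $x\in Z$, and then $z\in Z$ by (b), or $x$ is active, and then $z\in W_{(V,x)}$. This proves (C) and completes the stage.

\medskip\noindent\emph{Step 5: the gaps cannot be crossed.}
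Let $W=\bigcup_\alpha W_\alpha$, let $T$ be the closure of the union of all targets, and let $\Sigma=\bigcup_{i,\nu}\Sigma_{i,\nu}$. Then $T\subset\Sigma$, and $\Sigma$ meets each ball of radius $w$ in at most $p$ points. We claim that the compact set
\[
K=B\big((X\setminus W)\cup T,\;R\big)
\]
is $1$-bounded.

Suppose that $x_0,\dots,x_m$ is a $1$-chain in $K$ with $\rho(x_0,x_m)>D+w$. Choose $i$ with $f_i(x_0)=\Theta$, and let $\kappa$ be the $i$-block of $x_0$. Since $F_{i,N}=\emptyset$, property (C) applies to $\kappa$ at some stage and gives a height $h$. The chain must leave $\{f_i>0\}$, so it has a first term $z$ with $f_i(z)\le h$. Then $f_i(z)>h-1$, and the chain up to $z$ lies in $C_i$. Hence $z\in\kappa$ and $\rho(x_0,z)\le D$. On $B(z,w-1)$ we have $|f_i-h|\le w$, so this ball lies in $C_i$, and therefore in $\kappa$. By (C),
\begin{equation}\label{gap}
z'\in B(z,w-1)\cap\big((X\setminus W)\cup T\big)\implies\rho(z',\Sigma)<R+1 .
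\end{equation}

Since $\rho(z,x_m)>w$, for each $j=0,\dots,p$ the chain has a term $z_j$ with $jL\le\rho(z,z_j)<jL+1$. As $z_j\in K$, it is within $R$ of a point $z_j'\in(X\setminus W)\cup T$, and $\rho(z,z_j')<pL+1+R\le w-1$. By \eqref{gap} there is $y_j\in\Sigma$ with $\rho(z_j,y_j)<2R+1$. The $z_j$ are pairwise more than $L-1=4R+2$ apart, so $y_0,\dots,y_p$ are distinct. They all lie in $B(z,w)$. This contradicts the choice of $\Sigma$ and proves the claim.

By Lemma~\ref{metric}(3), $K$ has a $1$-bounded open neighborhood $U$. Choose a continuous $g\colon X\to[0,1]$ that equals $1$ on $X\setminus U$ and whose support $J$ misses $K$. Then (4) holds. Since $J\cap K=\emptyset$, the set $J$ is more than $R$ apart from both $X\setminus W$ and $T$. Together with (A), this gives (2) and (3).
\end{proof}

\section{Twisted groupoid $\Cst$-algebras over principal groupoids}\label{sec:main}

We now state our main theorem.

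\begin{thm}\label{main}
Let $(E,\iota,\pi)$ be a twist over a second-countable, locally compact, Hausdorff, principal and \'etale groupoid $G$ whose unit space has covering dimension $N$. Suppose that $G$ has finite dynamic asymptotic dimension or, more generally, that $G$ is the union of an increasing sequence of open subgroupoids, each of finite dynamic asymptotic dimension. Then
\[
\dn\big(\Cr(E;G)\big)\le N+1.
\]
\end{thm}

The proof is at the end of the section. It rests on the next proposition, which says that one color suffices for everything outside a single precompact subgroupoid. It plays the role of the twisted partition of unity in \cite[Section~3]{GLZZ}.

\begin{prop}\label{split}
Let $(E,\iota,\pi)$ be a twist over a principal, \'etale groupoid $G$ with compact unit space $X$, and suppose that $\dim X$ and $\dad(G)$ are finite. Put $A=\Cr(E;G)$. Let $\eps>0$, and let $\Ff\subset C_c(E;G)$ be a finite self-adjoint set of contractions, each supported over an open bisection. Then there are an open precompact subgroupoid $H\subset G$, a continuous $\chi\colon X\to[0,1]$, a finite-dimensional $\Cst$-algebra $F$, a c.p.c.\ map $\psi\colon A\to F$ and a c.p.c.\ order zero map $\phi\colon F\to A$ such that, for all $a\in\Ff$,
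\[
\chi^{1/2}a\chi^{1/2}\in\Cr(\pi^{-1}(H);H)\quad\text{and}\quad
\big\|a-\phi\psi(a)-\chi^{1/2}a\chi^{1/2}\big\|<\eps .
\]
\end{prop}

We need two lemmas. The first is an eigenvalue-shifting argument of a familiar kind, in the spirit of \cite{Voi}.

\begin{lemma}\label{rotation}
For all $n\ge1$ and $\eps>0$ there is $\delta_0>0$ with the following property. Let $t$ and $h$ be positive contractions and $v_1,\dots,v_n$ contractions in a unital $\Cst$-algebra $A$ such that
\[
th=0,\qquad tv_k=\tfrac kn v_k,\qquad v_k^*v_kh=h\qquad(1\le k\le n).
\]
Then there is a unitary $u\in A$ such that $\|utu^*-(t+h)\|\le1/n$, and such that $\|[u,a]\|\le\eps$ for every contraction $a$ whose commutators with $h$, the $v_k$ and the $v_k^*$ have norm at most $\delta_0$.
\end{lemma}

\begin{proof}
Let $e_0,\dots,e_n$ be the standard basis of $\mathbf C^{n+1}$, let $e_{jk}$ be the matrix units, and put $D=\diag(0,\frac1n,\dots,1)$. For $1\le k\le n$ choose a continuous path $V_k(\lambda)$, $\lambda\in[0,1]$, of unitaries that fix $e_j$ for $j\ne0,k$. We choose it to be the identity for $\lambda\le\frac{k-1}n$ and the transposition of $e_0$ and $e_k$ for $\lambda\ge\frac kn$. Put $U=V_n\cdots V_1$, so that $U(0)=1$.

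Let $\frac{k-1}n\le\lambda\le\frac kn$. Then $U(\lambda)DU(\lambda)^*$ multiplies $e_j$ by $\frac{j-1}n$ for $0<j<k$, and by $\frac jn$ for $j>k$. On the span of $e_0$ and $e_k$, both it and $D+\lambda e_{00}$ have spectrum in $[\frac{k-1}n,\frac kn]$. Hence
\begin{equation}\label{path}
\|U(\lambda)DU(\lambda)^*-D-\lambda e_{00}\|\le1/n\qquad(0\le\lambda\le1).
\end{equation}

Put $v_0=1$. The hypotheses give $hv_k=0$ for $k\ge1$, and $v_j^*v_k=0$ for distinct $j,k\ge1$. So $\Phi(f\otimes e_{jk})=v_jf(h)v_k^*$ defines a $*$-homomorphism $\Phi\colon C_0((0,1],M_{n+1})\to A$, and $t\Phi(z)=\Phi(Dz)$ for all $z$. The element $u=1+\Phi(U-1)$ is unitary, and $utu^*-t=\Phi(UDU^*-D)$. Since $h$ is the image of $\lambda\mapsto\lambda e_{00}$, the first estimate follows from \eqref{path}.

Finally, $u=1+\sum_{j,k}v_jf_{jk}(h)v_k^*$, where the functions $f_{jk}$ depend only on $n$. Approximating them by polynomials gives $\delta_0$.
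\end{proof}

The second lemma provides matrix coordinates around a point. It is here that the twist is trivialized. Let $G$, $A$ and $\Ff$ be as in Proposition~\ref{split}. By Lemma~\ref{length}, we may fix a length function such that every $a\in\Ff$ is supported over $\{\ell<1\}$. For open $O\subset X$ put $A_O=\overline{C_0(O)AC_0(O)}$. Functions in $C_b(O)$ act as multipliers of $A_O$.

\begin{lemma}\label{chart}
Let $R_1\ge1$, $\delta>0$ and $x\in X$. Write $B(x,R_1)=\{x_1,\dots,x_m\}$ and $\rho_i=\rho(x_i,x)$. There are
\begin{itemize}
\item an open neighborhood $O$ of $x$ and open bisections $\{(\sigma_i(y),y):y\in O\}$, for $1\le i\le m$, with pairwise disjoint ranges and with $\sigma_i(x)=x_i$,
\item a $*$-homomorphism $\theta\colon M_m(A_O)\to A$, and
\item a c.p.c.\ map $a\mapsto\tilde a$ from $A$ to $M_m(C_b(O))$,
\end{itemize}
such that the following hold for all $y\in O$ and $a\in\Ff$.
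\begin{enumerate}
\item $|\rho(\sigma_i(y),y)-\rho_i|<1$ and $B(y,R_1)\subset\{\sigma_1(y),\dots,\sigma_m(y)\}$.
\item For $g_1,\dots,g_m\in C_0(O)$, the element $\theta(\diag(g_i))$ is the function on $X$ that equals $g_i\circ\sigma_i^{-1}$ on $\sigma_i(O)$ and vanishes elsewhere.
\item $|\tilde a_{ij}(y)|=|a(\sigma_i(y),\sigma_j(y))|$ and $\|\tilde a(y)-\tilde a(x)\|\le\delta$.
\item If $c\in M_m(A_O)$ and $c_{ij}=0$ whenever $\max\{\rho_i,\rho_j\}>R_1-1$, then $a\theta(c)=\theta(\tilde ac)$ and $\theta(c)a=\theta(c\tilde a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose open bisections $B_i\ni(x_i,x)$ with pairwise disjoint ranges, over which $\pi$ has continuous sections. Choose contractions $w_i\in C_c(E;G)$ supported over $B_i$ and of modulus $1$ near $(x_i,x)$. Then $w_i^*w_j=0$ for $i\ne j$, and $\sum_iw_iw_i^*\le1$. Let $O$ be an open neighborhood of $x$ on which every $w_i^*w_i$ equals $1$, and let $\sigma_i$ be the map on $O$ induced by $B_i$. Define
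\[
\theta(c)=\sum_{i,j}w_ic_{ij}w_j^*,\qquad\tilde a_{ij}=\Delta(w_i^*aw_j)|_O .
\]
Then $\theta$ is a $*$-homomorphism, $a\mapsto\tilde a$ is c.p.c., and the convolution formula gives (2) and the equality in (3).

Balls are finite, so $B(x,R_1+\eta)=B(x,R_1)$ for some $\eta\in(0,1)$. The compact set $\{\ell\le R_1+\eta\}\setminus\bigcup_iB_i$ therefore contains no arrow with source $x$. By shrinking $O$ we can ensure that, for all $y\in O$,
\[
B(y,R_1+\eta)\subset\{\sigma_1(y),\dots,\sigma_m(y)\},\qquad|\rho(\sigma_i(y),y)-\rho_i|<\eta,
\]
and that the inequality in (3) holds. This gives (1) and (3).

For (4), let $\rho_j\le R_1-1$ and $f\in C_c(O)$. If $aw_jf$ is nonzero over an arrow $(z,y)$, then $y\in O$ and $\rho(z,\sigma_j(y))<1$. So $\rho(z,y)<R_1+\eta$, and $z=\sigma_i(y)$ for some $i$. For $e\in E$ over $(\sigma_i(y),y)$ we have $\tilde a_{ij}(y)=\overline{w_i(e)}\,(aw_j)(e)$ and $|w_i(e)|=1$. Hence $aw_jf=\sum_iw_i\tilde a_{ij}f$. Since $C_c(O)$ contains an approximate unit for $A_O$, the first identity in (4) follows. The second follows by taking adjoints, because $\Ff=\Ff^*$.
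\end{proof}

\begin{proof}[Proof of Proposition~\ref{split}]
Choose $n>3/\eps$, and let $\delta_0$ be given by Lemma~\ref{rotation} for $n$ and $\eps/3$. Choose $\delta>0$ with $3\delta\le\delta_0$ and $2\delta+\sqrt{5\delta}<\eps/3$.

The groupoid $G$ is amenable by Proposition~\ref{quoted}(4). Since $X$ is compact, we may normalize the functions in the definition of amenability \cite[Definition~5.6.13]{BO} and take square roots. This gives a nonnegative $\xi\in C_c(G)$ such that
\begin{equation}\label{xi}
\sum_y\xi(x,y)^2=1,\qquad\sum_y|\xi(x,y)-\xi(x',y)|^2\le\delta^2\quad\text{whenever }\rho(x,x')\le1 .
\end{equation}
Choose $R_0\ge0$ with $\xi(x,y)=0$ for $\rho(x,y)>R_0$, and put
\[
R_1=R_0+\delta^{-1}+2,\qquad R=2R_1+2 .
\]

Apply Lemma~\ref{chart} at each $x\in X$. In the resulting coordinates define
\[
\Xi(y)=\diag\big(\xi(\sigma_i(y),y)\big),\qquad
\beta=\diag\big(\min\{1,\max\{0,\delta(R_1-1-\rho_i)\}\}\big),\qquad \hat a=\tilde a(x).
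\]
So $\Xi\in M_m(C_b(O))$, while $\beta$ and $\hat a$ are scalar matrices. The $i$th entry of $\beta$ vanishes if $\rho_i>R_1-1$, and it equals $1$ if $\rho_i\le R_0+1$. Thus $\beta\Xi=\Xi$ by Lemma~\ref{chart}(1). For $a\in\Ff$, Lemma~\ref{chart}(3) shows that each $\tilde a(y)$ has at most one nonzero entry in each row and each column, and that $\hat a_{ij}\neq0$ implies $|\rho_i-\rho_j|\le1$. Hence
\begin{equation}\label{beta}
\|[\beta,\hat a]\|\le\delta,\qquad\|\tilde a-\hat a\|\le\delta\qquad(a\in\Ff).
\end{equation}

Finitely many of the sets $O$, say $O_1,\dots,O_P$, cover $X$. Apply Theorem~\ref{matching} to this cover, $n$ and $R$. For $\alpha\in I$, a subscript $\alpha$ on $m$, $\theta$, $\Xi$, $\beta$, $\tilde a$ or $\hat a$ refers to the coordinates on $O_{\tau(\alpha)}$. Using those coordinates, put $D_{\alpha,k}=\bigcup_i\sigma_i(T_{\alpha,k})$. This open set lies in $B(T_{\alpha,k},R_1+1)$. By Theorem~\ref{matching}(3), the sets $D_{\alpha,k}$ are pairwise disjoint and miss $B(J,\delta^{-1})$.

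\medskip\noindent\emph{The elements $h$, $t$ and $v_k$.}
By Lemma~\ref{metric}(4) there is a $\delta$-Lipschitz $h\in C(X)$ with $g\le h\le1$ and $\supp h\subset B(J,\delta^{-1})$. Then $\|[h,a]\|\le\delta$ for $a\in\Ff$. The compact set $B(\supp h,R_0)$ is covered by the $W_\alpha$. Choose nonnegative $p_\alpha\in C_c(W_\alpha)$ with $\sum_\alpha p_\alpha\le1$ everywhere and $\sum_\alpha p_\alpha=1$ on $B(\supp h,R_0)$.

Because $\pi$ has a continuous section over $S_{\alpha,k}$, there is $c_{\alpha,k}\in C_c(E;G)$ supported over $S_{\alpha,k}$ with $c_{\alpha,k}^*c_{\alpha,k}=p_\alpha$. It belongs to $A_{O_{\tau(\alpha)}}$. Choose $g_{\alpha,k}\in C_c(T_{\alpha,k})$ with values in $[0,1]$ and $g_{\alpha,k}c_{\alpha,k}=c_{\alpha,k}$. Define
\[
t=\sum_{\alpha,k}\frac kn\,\theta_\alpha(\beta_\alpha^2\otimes g_{\alpha,k}),\qquad
v_k=\sum_\alpha\theta_\alpha\big((1\otimes c_{\alpha,k})\Xi_\alpha\big).
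\]
By Lemma~\ref{chart}(2), the $(\alpha,k)$ summand of $t$ is a function in $C_0(D_{\alpha,k})$, and the $\alpha$ summand of $v_k$ lies in the right ideal $\overline{C_0(D_{\alpha,k})A}$. So $t$ is a positive contraction in $C(X)$ with $th=0$. Since $\beta_\alpha\Xi_\alpha=\Xi_\alpha$, we also have $tv_k=\frac knv_k$.

If $z_\alpha\in\overline{C_0(D_{\alpha,k})A}$ for each $\alpha$, then $z_\alpha^*z_{\alpha'}=0$ for $\alpha\ne\alpha'$, and so
\begin{equation}\label{column}
\Big(\sum_\alpha z_\alpha\Big)^*\Big(\sum_\alpha z_\alpha\Big)=\sum_\alpha z_\alpha^*z_\alpha .
\end{equation}
In particular $v_k^*v_k=\sum_\alpha\theta_\alpha(p_\alpha\Xi_\alpha^2)$. By Lemma~\ref{chart}(1) and (2), this is the function
\[
x\mapsto\sum_y\xi(x,y)^2\sum_\alpha p_\alpha(y),
\]
which is at most $1$ and equals $1$ on $\supp h$. Thus $t$, $h$ and the $v_k$ satisfy the hypotheses of Lemma~\ref{rotation}.

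\medskip\noindent\emph{The $v_k$ are approximately central.}
Fix $k$ and $a\in\Ff$. Write $c_\alpha=1\otimes c_{\alpha,k}$ and $b_\alpha=\tilde a_\alpha-\hat a_\alpha$. The scalar matrix $\hat a_\alpha$ commutes with $c_\alpha$, so Lemma~\ref{chart}(4) gives
\begin{equation}\label{three}
[a,v_k]=\sum_\alpha\theta_\alpha(b_\alpha c_\alpha\Xi_\alpha)-\sum_\alpha\theta_\alpha(c_\alpha b_\alpha\Xi_\alpha)+\sum_\alpha\theta_\alpha\big(c_\alpha[\tilde a_\alpha,\Xi_\alpha]\big).
\end{equation}
Equation~\eqref{column} applies to each of the three sums. We have $\|b_\alpha\|\le\delta$, and $c_\alpha^*c_\alpha=p_\alpha$ is central in $M_{m_\alpha}(C_b(O_{\tau(\alpha)}))$. So a summand $z_\alpha$ of either of the first two sums satisfies $z_\alpha^*z_\alpha\le\delta^2\theta_\alpha(p_\alpha\Xi_\alpha^2)$. Hence both sums have norm at most $\delta$.

A summand of the third sum satisfies
\[
z_\alpha^*z_\alpha=\theta_\alpha\big(p_\alpha[\tilde a_\alpha,\Xi_\alpha]^*[\tilde a_\alpha,\Xi_\alpha]\big).
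\]
The matrix inside is diagonal, because each row of $\tilde a_\alpha(y)$ has at most one nonzero entry. So $z_\alpha^*z_\alpha$ is a function on $X$. Given $x\in X$, there is at most one $x'$ with $|a(x',x)|\ne0$. If there is none, then all these functions vanish at $x$. Otherwise $\rho(x,x')<1$, and the value of $z_\alpha^*z_\alpha$ at $x=\sigma_j(y)$ is at most $p_\alpha(y)|\xi(x',y)-\xi(x,y)|^2$. By \eqref{xi},
\[
\sum_\alpha z_\alpha^*z_\alpha(x)\le\sum_y|\xi(x',y)-\xi(x,y)|^2\sum_\alpha p_\alpha(y)\le\delta^2 .
\]
Therefore $\|[a,v_k]\|\le3\delta$ by \eqref{three}. Since $\Ff=\Ff^*$, also $\|[a,v_k^*]\|\le3\delta$. Lemma~\ref{rotation} now gives a unitary $u\in A$ with
\begin{equation}\label{u}
\|utu^*-(t+h)\|<\eps/3,\qquad\|[u,a]\|\le\eps/3\quad(a\in\Ff).
\end{equation}

\medskip\noindent\emph{One color for $t+h$.}
Put $F=\bigoplus_{\alpha,k}M_{m_\alpha}$, and define
\[
\psi(a)=\big(\beta_\alpha\hat a_\alpha\beta_\alpha\big)_{\alpha,k},\qquad
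\phi'\big((z_{\alpha,k})\big)=\sum_{\alpha,k}\frac kn\,\theta_\alpha(z_{\alpha,k}\otimes g_{\alpha,k}).
\]
The map $\psi\colon A\to F$ is c.p.c. The summands of $\phi'$ are c.p.c.\ order zero maps into the pairwise orthogonal subalgebras $A_{D_{\alpha,k}}$, so $\phi'$ is c.p.c.\ of order zero. For $a\in\Ff$, Lemma~\ref{chart}(4) gives
\[
ta=\sum_{\alpha,k}\frac kn\,\theta_\alpha\big((\beta_\alpha^2\otimes g_{\alpha,k})\tilde a_\alpha\big),\qquad
at=\sum_{\alpha,k}\frac kn\,\theta_\alpha\big(\tilde a_\alpha(\beta_\alpha^2\otimes g_{\alpha,k})\big).
\]
By \eqref{beta} and orthogonality, both $ta$ and $at$ are within $2\delta$ of $\phi'\psi(a)$. In particular $\|[t,a]\|\le4\delta$. The map $\phi=u\phi'(\cdot)u^*$ is c.p.c.\ of order zero, and \eqref{u} gives
\begin{equation}\label{onecolor}
\|\phi\psi(a)-(t+h)a\|<2\delta+2\eps/3 .
\end{equation}

\medskip\noindent\emph{The remainder.}
Since $th=0$, the function $\chi=1-t-h$ takes values in $[0,1]$. Since $h\ge g$, it vanishes outside $U=\{g<1\}$. Let $H$ be the subgroupoid generated by $\{\ell<1\}\cap G|_U$. It is open, and it is precompact because $U$ is $1$-bounded. For $a\in\Ff$ and $f\in C_c(U)$, the element $faf$ is supported over $H$. Hence $\chi^{1/2}a\chi^{1/2}\in\Cr(\pi^{-1}(H);H)$.

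We have $\|[\chi,a]\|\le5\delta$. The elements $[\chi,a]$ and $[\chi^{1/2},a]$ are supported over a bisection, so their norms are supremum norms. The inequality $|\lambda^{1/2}-\mu^{1/2}|^2\le|\lambda-\mu|$ then gives $\|[\chi^{1/2},a]\|\le\sqrt{5\delta}$. Together with \eqref{onecolor}, this shows that
\[
\|a-\phi\psi(a)-\chi^{1/2}a\chi^{1/2}\|<2\delta+2\eps/3+\sqrt{5\delta}<\eps .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $A=\Cr(E;G)$. Suppose first that $\dad(G)<\infty$ and that $X$ is compact. Let $\Ff$ and $\eps$ be as in Proposition~\ref{split}, and take $H$, $\chi$, $F$, $\psi$ and $\phi$ from that proposition. By Proposition~\ref{quoted}(3), the subalgebra $B=\Cr(\pi^{-1}(H);H)$ has nuclear dimension at most $N$. So there are finite-dimensional $\Cst$-algebras $F_0,\dots,F_N$, c.p.c.\ maps $\psi_i'\colon B\to F_i$ and c.p.c.\ order zero maps $\phi_i\colon F_i\to B$ such that $\sum_i\phi_i\psi_i'$ is within $\eps$ of the identity on $\chi^{1/2}\Ff\chi^{1/2}$. Extend each $\psi_i'$ to a c.p.c.\ map on $A$ by Arveson's theorem, and put $\psi_i(a)=\psi_i'(\chi^{1/2}a\chi^{1/2})$. Then
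\[
\Big\|a-\phi\psi(a)-\sum_{i=0}^N\phi_i\psi_i(a)\Big\|<2\eps\qquad(a\in\Ff).
\]
This approximation uses $N+2$ order zero maps. The contractions supported over open bisections have dense span in $A$, so $\dn(A)\le N+1$.

If $\dad(G)<\infty$ and $X$ is not compact, then Proposition~\ref{quoted}(1) and the compact case show that the unitization of $A$ has nuclear dimension at most $N+1$. Hence so does its ideal $A$.

Finally, let $G$ be the increasing union of open subgroupoids $G_j$ with $\dad(G_j)<\infty$. Each $G_j$ is principal and \'etale with $\dim G_j^{(0)}\le N$, and each compact subset of $G$ lies in some $G_j$. By Proposition~\ref{quoted}(2), $A$ is the inductive limit of the algebras $\Cr(\pi^{-1}(G_j);G_j)$. All of these have nuclear dimension at most $N+1$, and so does $A$.
\end{proof}

\section{Applications}\label{sec:applications}

We first show that there is little room for improvement in Theorem~\ref{main}. Let $X_{\mathrm d}$ be the set of units $x$ that are isolated in $[x]$, or equivalently, whose orbit is a discrete subspace of $X$.

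\begin{prop}\label{lower}
For every twist $(E,\iota,\pi)$ over a principal, \'etale groupoid $G$ we have $\dim X_{\mathrm d}\le\dn(\Cr(E;G))$. In particular, if $G$ is as in Theorem~\ref{main} and $\dim X_{\mathrm d}=N$, then $\Cr(E;G)$ has nuclear dimension $N$ or $N+1$.
\end{prop}

\begin{proof}
For open $O\subset X$ put $W_O=\{x:|[x]\cap O|\le1\}$. This set is invariant, and it is closed because $G$ is \'etale. The set $X_{\mathrm d}$ is the union of the $\sigma$-compact sets $O\cap W_O$, where $O$ runs through a countable base. By the sum theorem it suffices to bound $\dim(O\cap W_O)$.

Restriction maps $\Cr(E;G)$ onto $\Cr(E|_{W_O};G|_{W_O})$. The only arrows between points of $O\cap W_O$ are units, so $C_0(O\cap W_O)$ is a hereditary subalgebra of this quotient. Hence $\dim(O\cap W_O)\le\dn(\Cr(E;G))$.
\end{proof}

A separable $\Cst$-algebra has nuclear dimension $0$ exactly when it is AF \cite[Remark~2.2]{WZ}. So for ample groupoids Theorem~\ref{main} gives the exact value.

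\begin{cor}\label{ample}
Let $E$ and $G$ be as in Theorem~\ref{main}, with totally disconnected unit space. Then $\Cr(E;G)$ has nuclear dimension $0$ if it is AF, and $1$ otherwise.
\end{cor}

The second case occurs, for example, for the Bunce--Deddens algebras, so the bound $N+1$ is attained when $N=0$. By \cite[Theorem~A]{AB}, the corollary applies to every second-countable, principal, ample groupoid with local polynomial growth of bounded degree.

\begin{cor}\label{actions}
Let $\Gamma$ be a countable group whose finitely generated subgroups are virtually nilpotent, for example any countable abelian group. If $\Gamma$ acts freely on a compact metrizable space $X$, then
\[
\dn\big(C(X)\rtimes_{\mathrm r}\Gamma\big)\le\dim X+1 .
\]
The same bound holds for every twist over $\Gamma\ltimes X$.
\end{cor}

\begin{proof}
We may assume that $\dim X<\infty$. Write $\Gamma$ as an increasing union of finitely generated subgroups $\Gamma_j$. An action with finite stabilizers of a finitely generated virtually nilpotent group on a finite-dimensional compact metric space has finite dynamic asymptotic dimension. This follows from \cite{Bar} and \cite{GWY}; see \cite[Corollary~C]{BL}. So the principal groupoid $\Gamma\ltimes X$ is the increasing union of the open subgroupoids $\Gamma_j\ltimes X$, each of finite dynamic asymptotic dimension, and Theorem~\ref{main} applies.
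\end{proof}

The theorem also improves the bound for non-principal groupoids in \cite[Corollary~5.5]{CDGHV}.

\begin{cor}\label{nonprincipal}
Let $G$ be an \'etale groupoid with closed orbits whose stability subgroups are abelian and vary continuously. Let $\mathcal A$ be its isotropy subgroupoid and $\widehat{\mathcal A}$ the spectrum of $\Cst(\mathcal A)$. If $\dad(G/\mathcal A)<\infty$, then $\dn(\Cst(G))\le\dim\widehat{\mathcal A}+1$.
\end{cor}

\begin{proof}
By \cite[Corollary~5.4 and the proof of Corollary~5.5]{CDGHV}, $\Cst(G)$ is isomorphic to the reduced algebra of a twist over $\widehat{\mathcal A}\rtimes(G/\mathcal A)$. This groupoid is principal and \'etale, its unit space is $\widehat{\mathcal A}$, and its dynamic asymptotic dimension is at most $\dad(G/\mathcal A)$. Now apply Theorem~\ref{main}.
\end{proof}

We finish with a family of examples that have discrete orbits and arbitrarily large, or infinite, dynamic asymptotic dimension.

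\begin{example}
Let $m\in\{1,2,\dots,\infty\}$, and let $\Gamma$ be the direct sum of $m$ copies of $\ZZ$. Embed $\Gamma$ in the product $K$ of $m$ copies of the $2$-adic integers, and let $\Gamma_+$ be the one-point compactification of $\Gamma$. The set
\[
Z=\{(\gamma,\gamma):\gamma\in\Gamma\}\cup(\{\infty\}\times K)\subset\Gamma_+\times K
\]
is compact and totally disconnected, and $\Gamma$ acts on it freely by translation. Let $\Gamma$ act on $X=Z\times[0,1]^N$ through the first factor. Then $\dim X=N$, and $X_{\mathrm d}$ contains $\{(0,0)\}\times[0,1]^N$. By Corollary~\ref{actions} and Proposition~\ref{lower}, the algebra of every twist over $\Gamma\ltimes X$ has nuclear dimension $N$ or $N+1$.

These algebras have elementary subquotients, so \cite{OAI} does not apply to them. The dynamic asymptotic dimension is at least the asymptotic dimension $m$ of $\Gamma$ \cite[Section~6]{GWY}. So \eqref{old} is at least $(N+1)(m+1)-1$, and it is infinite when $m=\infty$.
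\end{example}

\appendix
\section{Notation index}
\[
\begin{array}{cl}
X,\ X_{\mathrm d}&\text{the unit space, and the set of units with discrete orbit}\\
(x,y)&\text{the arrow with range $x$ and source $y$}\\
\Delta&\text{the conditional expectation onto }C_0(X)\\
\ell,\ \rho&\text{a length function and the metric it induces on the orbits}\\
B(x,\lambda),\ B(Y,\lambda)&\text{closed balls and neighborhoods for }\rho\\
b(\lambda)&\text{the largest cardinality of a ball of radius }\lambda\\
J,\ W_\alpha,\ T_{\alpha,k}&\text{the walls, sources and targets of Theorem~\ref{matching}}\\
A_O&\text{the hereditary subalgebra generated by }C_0(O)\\
\sigma_i,\ \theta,\ \tilde a&\text{the coordinates of Lemma~\ref{chart}}
\end{array}
\]

\end{document}
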